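\documentclass[reqno,11pt]{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Dx}{\mathcal{D}}
\newcommand{\Kp}{\mathcal{K}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{A P\'olya-type inequality for multiplicities of Dirichlet eigenvalues}
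\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Dirichlet eigenvalue $\lambda$ of multiplicity $r$ of a simply connected planar domain $\Omega$ of finite area satisfies $\lambda|\Omega|\ge 2\pi r(r+1)$, and we obtain a similar bound for domains with finitely many holes. Nothing is assumed about the boundary. It follows that on every such domain the multiplicity of the $n$th eigenvalue is $O(\sqrt n)$, with explicit constants. The classical nodal bounds are linear in $n$, and Weyl's law gives only $o(n)$ in this generality. The main step is to turn an eigenspace into a quaternionic space of solutions of a Dirac equation on the double of the domain. The other ingredient is the quaternionic Pl\"ucker inequality, which we need for potentials that are only square integrable.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

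Let $\Omega\subset\R^2$ be a domain, that is, a connected open set, of finite area $|\Omega|$. The Dirichlet problem
\begin{equation}\label{eq:dir}
-\Delta u=\lambda u\quad\text{in }\Omega,\qquad u\in H^1_0(\Omega),
\end{equation}
has discrete spectrum
\[
0<\lambda_1(\Omega)<\lambda_2(\Omega)\le\lambda_3(\Omega)\le\dots,
\]
where eigenvalues are repeated according to their multiplicities. We write $m_n(\Omega)$ for the multiplicity of $\lambda_n(\Omega)$. Weyl's law
\begin{equation}\label{eq:weyl}
\lambda_n(\Omega)|\Omega|=4\pi n+o(n),\qquad n\to\infty,
\end{equation}
holds with no assumption on the boundary \cite{Roz}. P\'olya \cite{Pol54} conjectured that its leading term is always a lower bound:
\begin{equation}\label{eq:polya}
\lambda_n(\Omega)|\Omega|\ge 4\pi n\qquad\text{for all }n\ge1.
\end{equation}
He proved this for tiling domains \cite{Pol61}. Filonov, Levitin, Polterovich and Sher proved it for disks and annuli \cite{FLPS,FLPS-Ann}. The Dirichlet and Neumann versions are now known for balls in all dimensions \cite{FLPS,FLPS-Neu,Li}, and Tang and Wang \cite{TW} recently proved \eqref{eq:polya} for all bounded simply connected planar domains.

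The appeal of \eqref{eq:polya} is that it controls the error in \eqref{eq:weyl} at every index and without reference to the boundary. The control is one-sided, and says little about how large the jumps of the eigenvalue counting function can be. These jumps are the multiplicities, and the known estimates for them are of two kinds.

Estimates of the first kind come from the topology of nodal sets, following Cheng \cite{Che}. They are universal but linear in the index: for instance, $m_n\le 2n-1$ by Nadirashvili \cite{Nad}, with the additive constant improved in \cite{HMN}; see \cite{BH} for a detailed account. Estimates of the second kind depend on the regularity of the boundary. For smooth domains, $m_n=O(\sqrt n)$ follows from the remainder estimate in Weyl's law \cite{See}, or from bounds on the order of vanishing of eigenfunctions \cite{DF}. For rough domains the remainder estimates deteriorate \cite{NS}. For a general simply connected domain we know of no earlier asymptotic bound better than $m_n=o(n)$, which follows from \eqref{eq:weyl}.

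Our main result has the same form as \eqref{eq:polya}, with the index replaced by a \emph{quadratic} function of the multiplicity.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be a simply connected domain of finite area, and let $\lambda$ be an eigenvalue of \eqref{eq:dir} of multiplicity $r$. Then
\begin{equation}\label{eq:main}
\lambda|\Omega|\ge 2\pi r(r+1).
\end{equation}
\end{theorem}

The method also applies to multiply connected domains, for which \eqref{eq:polya} is open. We say that $\Omega$ has $h$ \emph{holes} if its complement in the Riemann sphere has $h+1$ connected components.

\begin{theorem}\label{thm:holes}
Let $\Omega\subset\R^2$ be a domain of finite area with $h<\infty$ holes, and let $\lambda$ be an eigenvalue of \eqref{eq:dir} of multiplicity $r$. Then
\begin{equation}\label{eq:holes}
\lambda|\Omega|\ge 2\pi s\bigl(r+1-h(s+1)\bigr)\qquad\text{for all }s\in\{1,\dots,r\}.
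\end{equation}
In particular, if $h\ge1$, then
\begin{equation}\label{eq:holes2}
r\le 2h-1+\sqrt{\frac{2h\lambda|\Omega|}{\pi}}.
\end{equation}
\end{theorem}

Thus the square root bound holds for all finitely connected domains, however rough.

\begin{corollary}\label{cor:index}
Let $\Omega\subset\R^2$ be a domain of finite area with $h<\infty$ holes and inradius $\rho$.
\begin{enumerate}[\rm(i)]
\item If $h=0$, then
\[
m_n(\Omega)<\frac53\,\frac{\sqrt{|\Omega|}}{\rho}\,\sqrt n\quad\text{for all }n\ge1,
\qquad
\limsup_{n\to\infty}\frac{m_n(\Omega)}{\sqrt n}\le\sqrt2.
\]
\item If $h\ge1$, then
\[
m_n(\Omega)<2h-1+\frac{10}3\,\frac{\sqrt{|\Omega|}}{\rho}\,\sqrt{hn}\quad\text{for all }n\ge1,
\qquad
\limsup_{n\to\infty}\frac{m_n(\Omega)}{\sqrt n}\le\sqrt{8h}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:hemisphere}
The unit hemisphere is not covered by our theorems, but it explains the form of \eqref{eq:main}. Its area is $2\pi$, and its Dirichlet eigenvalues are the numbers $r(r+1)$, with multiplicity $r$ and largest index $n=r(r+1)/2$. So it turns both \eqref{eq:polya} and \eqref{eq:main} into equalities, for every $r$.
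\end{remark}

\begin{remark}\label{rem:scope}
We do not prove P\'olya's conjecture for any new class of domains. It remains open for general multiply connected planar domains and in higher dimensions. We also do not know whether the order $\sqrt n$ in Corollary \ref{cor:index} is attained by planar domains, or whether the factor $\sqrt{|\Omega|}/\rho$ can be replaced by an absolute constant. The proof is specific to the Dirichlet condition.
\end{remark}

The proof starts from the familiar fact that the Helmholtz equation can be written as a Dirac equation; for the Dirichlet condition in this setting see \cite{SchK}. We first map $\Omega$ conformally onto a domain bounded by circles and form its double, a closed Riemann surface of genus $h$. Since a Dirichlet eigenfunction vanishes on the boundary, the corresponding spinor extends to a solution on the whole double, and no boundary term appears. All the geometry of $\Omega$ goes into a potential whose squared $L^2$ norm is $\lambda|\Omega|/2$. Moreover, $r$ independent eigenfunctions give $r$ solutions which are independent over the \emph{quaternions}. To our knowledge, this reduction of the multiplicity problem is new.

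We then use the quaternionic Pl\"ucker inequality of Ferus, Leschke, Pedit and Pinkall \cite{FLPP}, who applied it to multiplicities of Dirac eigenvalues on closed surfaces. For one solution on the sphere it goes back to B\"ar \cite{Bar}, and the quadratic growth on the sphere was conjectured by Taimanov \cite{Tai}. The potentials in \cite{FLPP} are smooth. Ours are discontinuous even for smooth domains, and in general they are only square integrable. An extension of the Pl\"ucker formula to such potentials, by B\"acklund transformations, appears in the preprint \cite{SchM} of M.~U.~Schmidt. We claim no novelty for the Pl\"ucker inequality, but we prove in full the version that we need.

\subsection*{Plan of the paper}
\addcontentsline{toc}{subsection}{Plan of the paper}
In \S\ref{sec:prelim} we set up the Dirac equation and state the local properties of its solutions. In \S\ref{sec:double} we pass from eigenfunctions to solutions on the double. The Pl\"ucker inequality is proved in \S\ref{sec:plucker}, and the main results are deduced in \S\ref{sec:proofs}. Appendix \ref{app:smooth} contains the computations for smooth potentials, and Appendix \ref{app:rough} extends them to square integrable ones.

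\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and setup}

We write the quaternions as $\HH=\C\oplus\jj\,\C$, where $\jj^2=-1$ and $c\,\jj=\jj\,\bar c$ for $c\in\C$. For an $\HH$-valued function $\Psi=F_1+\jj F_2$ of $z=x+\ii y$, set
\[
\partial\Psi:=\tfrac12(\Psi_x-\Psi_y\ii)=\partial F_1+\jj\,\partial F_2,\qquad
\dbar\Psi:=\tfrac12(\Psi_x+\Psi_y\ii)=\dbar F_1+\jj\,\dbar F_2 .
\]
For a complex-valued function $p$, called the \emph{potential}, we consider the Dirac equation
\begin{equation}\label{eq:dirac}
\dbar\Psi=\Psi\,\jj\,p,
\qquad\text{that is,}\qquad
\dbar F_1=-p\,\overline{F_2},\quad \dbar F_2=p\,\overline{F_1}.
\end{equation}

\begin{definition}\label{def:sol}
Let $p\in L^2_\loc$ on an open subset of $\C$. A \emph{solution} with potential $p$ is a function $\Psi\in L^4_\loc$ satisfying \eqref{eq:dirac} in the sense of distributions. It \emph{vanishes} at a point $z_1$ if $|\Psi(z)|/|z-z_1|$ belongs to $L^4$ near $z_1$.
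\end{definition}

Solutions may be discontinuous, which is why vanishing needs a definition. They form a vector space over $\HH$ under multiplication by constants on the \emph{left}. Dimensions of spaces of solutions are always taken over $\HH$.

Let $z=z(w)$ be a holomorphic change of coordinate, and let $\gamma$ be a holomorphic function without zeros. If $\Psi$ solves \eqref{eq:dirac}, then
\begin{equation}\label{eq:gauge}
\widetilde\Psi=\Psi\gamma\quad\text{is a solution in the coordinate $w$ with potential}\quad
\widetilde p=p\,\overline{z'}\,\gamma/\bar\gamma .
\end{equation}
Hence \eqref{eq:dirac} makes sense on a compact connected Riemann surface $\Sigma$ with a holomorphic line bundle $L$. A potential on $L$, and a solution on $L$, are families of functions in local trivialisations which are related by \eqref{eq:gauge}, with $\gamma$ the transition functions of $L$. The \emph{energy}
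\[
\En(p):=\int_\Sigma|p|^2\,\dr x\,\dr y
\]
does not depend on the choices. If $L$ is the canonical bundle $K$, then $\gamma=z'$, and $F_1$, $F_2$ and $p$ all transform as $(1,0)$-forms. Recall that $\deg K=2g-2$, where $g$ is the genus of $\Sigma$.

\subsection{Properties of solutions and Darboux transformations}

Given a solution $X$ which is non-zero almost everywhere, define complex functions $a$ and $p_X$, and an operator $\Dx_X$, by
\begin{equation}\label{eq:darboux}
X^{-1}\partial X=a-\jj\,p_X,\qquad \Dx_X\Psi:=\partial\Psi-\Psi X^{-1}\partial X .
\end{equation}
This is the analogue of the Darboux transformation of a one-dimensional Schr\"odinger operator. The operator $\Dx_X$ is left $\HH$-linear and annihilates $X$.

\begin{lemma}\label{lem:smooth}
Let $p$ be smooth, and let $X$ and $\Psi$ be smooth solutions, with $X$ nowhere zero. Put $f:=\Psi X^{-1}$ and $\Phi:=\Dx_X\Psi$. Then
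\begin{gather}
f_xX=\Phi,\qquad f_yX=\Phi\,\ii,\label{eq:df}\\
\dbar\Phi=\Phi\,\jj\,p_X,\label{eq:newdirac}\\
\Delta\log|X|=2|p_X|^2-2|p|^2.\label{eq:logX}
\end{gather}
\end{lemma}

For the proof, see Appendix \ref{app:smooth}. The next lemma describes what survives for rough potentials.

\begin{lemma}\label{lem:rough}
Let $p\in L^2_\loc(O)$, where $O\subset\C$ is open.
\begin{enumerate}[\rm(i)]
\item Every solution $\Psi$ belongs to $L^t_\loc$ for all $t<\infty$ and to $W^{1,t}_\loc$ for all $t<2$. Near each point, either $\Psi=0$ almost everywhere, or $\log|\Psi|$ is integrable and
\[
\Delta\log|\Psi|\ge-2|p|^2
\]
in the sense of distributions.
\item Each point of $O$ has a neighbourhood $U$ carrying a solution $Y$, non-zero almost everywhere, with the following properties. For every solution $\Psi$ on $O$, the function $\Psi Y^{-1}$ has a representative in $C^{0,5/6}(U)$, and $\Psi$ vanishes at $z_1\in U$ if and only if this representative does. In that case $\Psi\,(z-z_1)^{-1}$ is a solution with potential $p\,\overline{(z-z_1)}/(z-z_1)$.
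\item Let $X$ be a solution which vanishes at no point. Then $p_X\in L^2_\loc$, $\log|X|\in L^1_\loc$, and
\begin{equation}\label{eq:logXineq}
\Delta\log|X|\ge2|p_X|^2-2|p|^2
\end{equation}
in the sense of distributions. For every solution $\Psi$, the function $\Dx_X\Psi$ is a solution with potential $p_X$, and it is zero only if $\Psi X^{-1}$ is locally constant.
\end{enumerate}
\end{lemma}

For the proof, see Appendix \ref{app:rough}.

\section{From eigenfunctions to spinors via doubling}\label{sec:double}

\subsection{Main result and approach}

In this section we prove

\begin{prop}\label{prop:double}
Let $\Omega$ be a domain of finite area with $h$ holes, and suppose that no component of its complement in the Riemann sphere is a single point. Let $\lambda$ be an eigenvalue of \eqref{eq:dir} of multiplicity $r$. Then there exist a compact Riemann surface $\Sigma$ of genus $h$ and a potential $p$ on its canonical bundle such that
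\[
\En(p)=\frac{\lambda|\Omega|}{2}
\]
and the space of solutions has dimension at least $r$.
\end{prop}

By Koebe's theorem \cite[Ch.~V, \S6]{Gol}, there is a conformal map $\varphi:D\to\Omega$, where $D$ is a bounded domain whose boundary consists of $h+1$ disjoint circles. Let $\Sigma$ be the Schottky double of $D$. It has genus $h$ and carries an antiholomorphic involution $\sigma$, which fixes $\partial D$ and exchanges the two copies of $D$. Define a $(1,0)$-form $p$ almost everywhere on $\Sigma$ by
\begin{equation}\label{eq:p}
p:=\frac{\sqrt\lambda}{2}\,\dr\varphi\quad\text{on }D,\qquad p:=\overline{\sigma^*p}\quad\text{on }\sigma(D).
\end{equation}
It is holomorphic off $\partial D$, and
\[
\En(p)=2\cdot\frac\lambda4\int_D|\varphi'|^2\,\dr x\,\dr y=\frac{\lambda|\Omega|}2 .
\]
For a real eigenfunction $u$ with eigenvalue $\lambda$, set $v:=u\circ\varphi$ on $D$. The Dirichlet integral is conformally invariant and $D$ is bounded, so $v\in H^1_0(D)$. Also,
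\begin{equation}\label{eq:v}
\Delta v+4|p|^2v=0\qquad\text{in }D.
\end{equation}
Extend $v$ to $\Sigma$ by $v\circ\sigma=-v$, and put
\begin{equation}\label{eq:Psiu}
\Psi_u:=\partial v+\jj\,p\,v .
\end{equation}
Proposition \ref{prop:double} follows at once from the next three lemmas.

\begin{lemma}\label{lem:L4}
$\Psi_u$ belongs to $L^4$ on $\Sigma$.
\end{lemma}

\begin{lemma}\label{lem:across}
$\Psi_u$ satisfies \eqref{eq:dirac} in the sense of distributions on the whole of $\Sigma$.
\end{lemma}

\begin{lemma}\label{lem:indep}
If real eigenfunctions $u_1,\dots,u_r$ with eigenvalue $\lambda$ are linearly independent, then $\Psi_{u_1},\dots,\Psi_{u_r}$ are linearly independent over $\HH$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:L4}}

By symmetry it is enough to work in $D$. Let $\delta(z)$ be the distance from $z$ to $\partial D$. As $p$ is holomorphic and square integrable in $D$, the mean value inequality gives
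\begin{equation}\label{eq:bloch}
\delta(z)^2|p(z)|^2\le\frac1\pi\int_{|w-z|<\delta(z)}|p|^2\longrightarrow0\qquad\text{uniformly as }\delta(z)\to0 .
\end{equation}
So, for any $\epsilon>0$, we can write $4|p|^2=V_1+V_2$ with $0\le V_1\le\epsilon\delta^{-2}$ and $V_2$ bounded.

Let $t\in\{2,4\}$, and let $t'$ be the conjugate exponent. Since $\partial D$ is smooth, $-\Delta:W^{1,t}_0(D)\to W^{-1,t}(D)$ is an isomorphism. By Hardy's inequality,
\[
\left|\int_DV_1\,\xi\,\eta\right|\le\epsilon\,\|\xi/\delta\|_{t}\,\|\eta/\delta\|_{t'}\le C\epsilon\,\|\nabla\xi\|_{t}\,\|\nabla\eta\|_{t'},
\qquad \xi\in W_0^{1,t}(D),\ \eta\in W_0^{1,t'}(D).
\]
Hence, for small $\epsilon$, the operator $-\Delta-V_1$ is an isomorphism for both values of $t$. By \eqref{eq:v},
\[
(-\Delta-V_1)v=V_2v\in L^2(D)\subset W^{-1,4}(D).
\]
Solvability for $t=4$ and uniqueness for $t=2$ show that $v\in W^{1,4}_0(D)$. Finally, $|pv|\le C|v|/\delta$ by \eqref{eq:bloch}, and this belongs to $L^4(D)$ by Hardy's inequality.\qed

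\subsection{Proof of Lemma \ref{lem:across}}

Here $F_1=\partial v$ and $F_2=pv$. As $v$ is real, the two equations in \eqref{eq:dirac} read
\begin{equation}\label{eq:two}
\tfrac14\Delta v=-|p|^2v,\qquad \dbar(pv)=p\,\dbar v .
\end{equation}
Both hold off $\partial D$. We have to show that they hold across it.

For the first, note that the odd extension $v$ belongs to $H^1(\Sigma)$. By \eqref{eq:bloch} and Hardy's inequality, the weak form of \eqref{eq:v} holds for all test functions in $H^1_0(D)$. Split a smooth test function on $\Sigma$ into parts which are even and odd under $\sigma$. The even part contributes zero to both sides, because $v$ is odd and the measure $|p|^2\dr x\,\dr y$ is $\sigma$-invariant. The odd part restricts to an element of $H^1_0(D)$. This proves the first equation.

For the second, the Dirichlet condition allows us to choose smooth functions $v_n$ on $\Sigma$ which vanish near $\partial D$ and converge to $v$ in $H^1(\Sigma)$. Since $p$ is holomorphic on the support of $v_n$, we have $\dbar(pv_n)=p\,\dbar v_n$ on $\Sigma$. Since $p\in L^2$, we have $pv_n\to pv$ and $p\,\dbar v_n\to p\,\dbar v$ in $L^1$. The second equation follows.\qed

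\subsection{Proof of Lemma \ref{lem:indep}}

Suppose that $\sum_k(\alpha_k+\jj\beta_k)\Psi_{u_k}=0$ with $\alpha_k,\beta_k\in\C$. We use $\varphi$ as a coordinate on $D$, that is, we work in $\Omega$. There the potential is the constant $\kappa:=\sqrt\lambda/2$, and
\[
(\alpha+\jj\beta)(\partial u+\jj\kappa u)=\left(\alpha\,\partial u-\kappa\bar\beta u\right)+\jj\left(\beta\,\partial u+\kappa\bar\alpha u\right).
\]
Hence the functions $A:=\sum_k\alpha_ku_k$ and $B:=\sum_k\beta_ku_k$ satisfy
\begin{equation}\label{eq:AB}
\partial A=\kappa\overline B,\qquad\partial B=-\kappa\overline A
\end{equation}
in $\Omega$. They belong to $H^1_0(\Omega)$, so their extensions by zero belong to $H^1(\R^2)$ and satisfy \eqref{eq:AB} on the whole plane. Therefore
\[
\tfrac14\Delta A=\kappa\,\dbar\,\overline B=\kappa\,\overline{\partial B}=-\kappa^2A\qquad\text{in }\R^2 .
\]
The Fourier transform of $A\in L^2(\R^2)$ is thus supported on a circle, so $A=0$. Then $B=0$ by \eqref{eq:AB}, and all $\alpha_k$ and $\beta_k$ vanish.\qed

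\section{The Pl\"ucker inequality via Darboux transformations}\label{sec:plucker}

\subsection{Summary}

The following is the inequality of \cite{FLPP} for potentials of finite energy; compare \cite{SchM}.

\begin{prop}\label{prop:plucker}
Let $\Sigma$ be a compact Riemann surface of genus $g$, let $L$ be a holomorphic line bundle of degree $d$, and let $p$ be a potential on $L$ of finite energy. If there is a space $H$ of solutions of dimension $r\ge1$, then
\begin{equation}\label{eq:plucker}
\En(p)\ge-\pi\bigl(rd+r(r-1)(g-1)\bigr).
\end{equation}
\end{prop}

We argue by induction on $r$. A Darboux transformation removes one solution, and changes the degree and the energy in a controlled way. To apply it we need a solution which vanishes nowhere.

We will integrate local inequalities as follows. Choose a smooth Hermitian metric on $L$, written in local trivialisations as $|\Psi|\,\mathrm e^{-\theta}$. The forms $\Delta\theta\,\dr x\,\dr y$ agree on overlaps, and their integral over $\Sigma$ is $2\pi d$. If $\log|\Psi|$ is locally integrable, then $\log|\Psi|-\theta$ is a globally defined function, whose distributional Laplacian has integral zero. Thus
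\begin{equation}\label{eq:PL}
\int_\Sigma\Delta\log|\Psi|\,\dr x\,\dr y=2\pi d,
\end{equation}
where the left-hand side is the value of a distribution on the constant function $1$.

\subsection{One solution}

Let $\Psi$ be a non-zero solution. The two alternatives in Lemma \ref{lem:rough}(i) hold on disjoint open sets which cover $\Sigma$. As $\Sigma$ is connected, the second holds everywhere. Then \eqref{eq:PL} gives $2\pi d\ge-2\En(p)$, that is,
\begin{equation}\label{eq:one}
\En(p)\ge-\pi d .
\end{equation}
This is \eqref{eq:plucker} for $r=1$.

\subsection{Removing zeros}

\begin{lemma}\label{lem:divide}
Let $H$ be a finite-dimensional space of solutions on $L$, and let $P\in\Sigma$. The elements of $H$ which vanish at $P$ form a subspace of codimension at most one. This subspace is isomorphic to a space of solutions on a line bundle of degree $d-1$, with a potential of the same energy.
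\end{lemma}

\begin{proof}
By Lemma \ref{lem:rough}(ii), the subspace is the kernel of the linear map $\Psi\mapsto(\Psi Y^{-1})(P)\in\HH$. Take a coordinate $z$ centred at $P$. Near $P$, replace each $\Psi$ in the subspace by $\Psi z^{-1}$, and replace $p$ by $p\bar z/z$. By Lemma \ref{lem:rough}(ii) and \eqref{eq:gauge}, this gives solutions and a potential on the bundle $L(-P)$. The modulus of the potential is unchanged.
\end{proof}

We call $P$ a \emph{base point} of $H$ if all elements of $H$ vanish at $P$.

\begin{lemma}\label{lem:generic}
A non-zero finite-dimensional space of solutions without base points contains a solution which vanishes at no point.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:rough}(ii) and compactness, $\Sigma$ is covered by finitely many closed coordinate discs $U$, each with a solution $X_U\in H$ vanishing at no point of $U$. Fix one of them, and complete $X_U$ to a basis $X_U,\Psi_2,\dots,\Psi_r$ of $H$. If the discs are small enough, the functions $f_k:=\Psi_kX_U^{-1}$ belong to $C^{0,5/6}(U)$, and $c_1X_U+\sum_{k\ge2}c_k\Psi_k$ vanishes at $z\in U$ exactly when
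\[
c_1=-\sum_{k\ge2}c_kf_k(z).
\]
For fixed $c_2,\dots,c_r$, the values of the right-hand side form a set of Hausdorff dimension at most $12/5$, hence a null set in $\HH\cong\R^4$. By Fubini's theorem, the closed set of elements of $H$ vanishing somewhere in $U$ has measure zero. Finitely many such sets cannot cover $H$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:plucker}}

Let $r\ge2$, and assume the result for $r-1$. If $H$ has a base point, Lemma \ref{lem:divide} lowers $d$ by one without changing $r$ or the energy. This only makes \eqref{eq:plucker} stronger, and by \eqref{eq:one} it can happen only finitely many times. So we may assume that there are no base points. By Lemma \ref{lem:generic}, some $X\in H$ vanishes at no point.

Under the change \eqref{eq:gauge}, the definitions \eqref{eq:darboux} give
\[
\Dx_{\widetilde X}\widetilde\Psi=(\Dx_X\Psi)\,z'\gamma,\qquad p_{\widetilde X}=p_X\,z'\,\gamma/\bar\gamma .
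\]
This is the rule \eqref{eq:gauge} with $\gamma$ replaced by $z'\gamma$. Therefore $p_X$ is a potential on the bundle $L\otimes K$, which has degree $d+2g-2$. By Lemma \ref{lem:rough}(iii), $p_X$ has finite energy, and $\Dx_X$ maps $H$ to solutions with this potential. The kernel of this map is $\HH X$, so its image has dimension $r-1$. The induction hypothesis gives
\[
\En(p_X)\ge-\pi\bigl((r-1)(d+2g-2)+(r-1)(r-2)(g-1)\bigr)=-\pi\bigl((r-1)d+r(r-1)(g-1)\bigr).
\]
On the other hand, \eqref{eq:logXineq} and \eqref{eq:PL} give
\[
\En(p)\ge\En(p_X)-\pi d .
\]
Together, these two bounds yield \eqref{eq:plucker}.\qed

\section{Completing the proofs}\label{sec:proofs}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:holes}}

A component of the complement of $\Omega$ which is a single point is an isolated puncture. It cannot be the point at infinity, since $|\Omega|<\infty$. Filling such punctures changes neither $H^1_0(\Omega)$ nor $|\Omega|$. It decreases $h$, which only strengthens \eqref{eq:holes}. So we may assume that Proposition \ref{prop:double} applies.

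We obtain an $r$-dimensional space of solutions on a bundle of degree $2h-2$, over a surface of genus $h$, with energy $\lambda|\Omega|/2$. Let $1\le s\le r$. Applying Lemma \ref{lem:divide} $r-s$ times, we get at least $s$ independent solutions on a bundle of degree $2h-2-(r-s)$, with the same energy. By Proposition \ref{prop:plucker},
\[
\frac{\lambda|\Omega|}2\ge\pi s\bigl(r-s-2(h-1)-(s-1)(h-1)\bigr)=\pi s\bigl(r+1-h(s+1)\bigr).
\]
This is \eqref{eq:holes}. Taking $h=0$ and $s=r$ gives Theorem \ref{thm:main}.

Now let $h\ge1$, and put $b:=r+1-h$. If $b<0$, then \eqref{eq:holes2} is obvious. Otherwise let $s\in\{0,\dots,r\}$ be an integer nearest to $b/(2h)$. Inequality \eqref{eq:holes} also holds trivially for $s=0$, so
\[
\frac{\lambda|\Omega|}{2\pi}\ge s(b-hs)=\frac{b^2}{4h}-h\left(s-\frac b{2h}\right)^2\ge\frac{b^2}{4h}-\frac h4 .
\]
Thus $b\le h+\sqrt{2h\lambda|\Omega|/\pi}$, which is \eqref{eq:holes2}.\qed

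\subsection{Proof of Corollary \ref{cor:index}}

The bounds on the upper limits follow by substituting \eqref{eq:weyl} into \eqref{eq:main} and \eqref{eq:holes2}.

For the bounds valid for all $n$, we use the inequality $\lambda_{n+1}\le3n\lambda_1$ of Cheng and Yang \cite{CY} for bounded planar domains. It extends to domains of finite area by exhaustion. Comparison with an inscribed disk gives $\lambda_1\le j_{0,1}^2\rho^{-2}$, where $j_{0,1}<2.405$ is the first positive zero of the Bessel function $J_0$. Hence
\[
\lambda_n(\Omega)|\Omega|\le3j_{0,1}^2\,n\,\frac{|\Omega|}{\rho^2}\qquad\text{for all }n\ge1.
\]
We substitute this into \eqref{eq:main} and \eqref{eq:holes2}, and note that $j_{0,1}\sqrt{3/(2\pi)}<5/3$ and $j_{0,1}\sqrt{6/\pi}<10/3$.\qed

\appendix

\section{Identities for smooth potentials}\label{app:smooth}

We prove Lemma \ref{lem:smooth}. Since $\Psi=fX$ and $X$ solve the same equation,
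\[
0=\dbar\Psi-f\,\dbar X=\tfrac12(f_xX+f_yX\ii),\qquad
\Phi=\partial\Psi-f\,\partial X=\tfrac12(f_xX-f_yX\ii).
\]
This gives \eqref{eq:df}.

Put $\alpha_1:=X^{-1}X_x$ and $\alpha_2:=X^{-1}X_y$. We have $X_x=\dbar X+\partial X$ and $X_y\ii=\dbar X-\partial X$. So, by \eqref{eq:dirac} and \eqref{eq:darboux},
\begin{equation}\label{eq:alphas}
\alpha_1=a+\jj(p-p_X),\qquad\alpha_2\ii=-a+\jj(p+p_X).
\end{equation}
By \eqref{eq:df}, $f_x=\Phi X^{-1}$ and $f_y=\Phi\ii X^{-1}$. Equality of the mixed derivatives of $f$ gives $\Phi_y-\Phi\alpha_2=\Phi_x\ii-\Phi\ii\alpha_1$. Multiplying on the right by $\ii$, we get
\[
2\dbar\Phi=\Phi\,(\alpha_2\ii-\ii\alpha_1\ii).
\]
Since $\ii\alpha_1\ii=-a+\jj(p-p_X)$, the bracket equals $2\jj p_X$. This proves \eqref{eq:newdirac}.

Equality of the mixed derivatives of $X$ gives
\begin{equation}\label{eq:MC}
\partial_x\alpha_2-\partial_y\alpha_1=\alpha_2\alpha_1-\alpha_1\alpha_2 .
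\end{equation}
By \eqref{eq:alphas}, $\alpha_1=a+\jj b_1$ and $\alpha_2=a\ii+\jj b_2$, where $b_1=p-p_X$ and $b_2=-\ii(p+p_X)$. The $\C$-component of \eqref{eq:MC} is therefore
\[
2\ii\,\dbar a=\overline{b_1}b_2-\overline{b_2}b_1=2\ii\left(|p_X|^2-|p|^2\right).
\]
Finally, $\partial_x\log|X|=\operatorname{Re}\alpha_1=\operatorname{Re}a$ and $\partial_y\log|X|=\operatorname{Re}\alpha_2=-\operatorname{Im}a$. Thus $a=2\partial\log|X|$ and $2\dbar a=\Delta\log|X|$, which proves \eqref{eq:logX}.\qed

\section{Proofs of some technical results}\label{app:rough}

We prove Lemma \ref{lem:rough}. All its statements are local. Let $B_R$ be the disc of radius $R$ centred at the origin. Dilations preserve the $L^2$ norm of a potential, by \eqref{eq:gauge}. So we may assume that $\overline{B_1}\subset O$ and that $\|p\|_{L^2(B_1)}<\epsilon$, with $\epsilon$ as small as we wish. We pass to subsequences without comment.

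\subsection{An interior estimate}

Let
\[
TG(z):=\frac1\pi\int_{B_1}G(w)\,(z-w)^{-1}\,\dr A(w)
\]
be the Cauchy transform, so that $\dbar TG=G$ in $B_1$. For $2<t<\infty$ put $t_*:=2t/(t+2)\in(1,2)$. We use the standard bounds \cite[Ch.~4]{AIM}
\[
\|TG\|_{t}\le C_t\|G\|_{t_*},\qquad\|\nabla TG\|_{t_*}\le C_t\|G\|_{t_*}.
\]
By H\"older's inequality, the operator $\Kp_p\Psi:=T(\Psi\jj p)$ has norm at most $C_t\|p\|_2$ on $L^t(B_1)$.

Let $\Psi$ be a solution, and let $\eta\in C_0^\infty(B_1)$ be real. Then
\[
(1-\Kp_p)(\eta\Psi)=T(\Psi\,\dbar\eta).
\]
Let $t\ge4$, and take $\epsilon$ so small that $\Kp_p$ has norm at most $1/2$ on both $L^4$ and $L^t$. Summing the Neumann series, we find that $\eta\Psi\in L^t$ and
\begin{equation}\label{eq:interior}
\|\eta\Psi\|_t\le C_{t,\eta}\,\|\Psi\|_{L^{t_*}(\operatorname{supp}\eta)} .
\end{equation}
Hence solutions belong to $L^t_\loc$ for all finite $t$. By the gradient bound for $T$, they also belong to $W^{1,t}_\loc$ for all $t<2$.

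\subsection{Approximation, and the proof of Lemma \ref{lem:rough}(i)}\label{sec:approx}

From now on $\epsilon$ is a small absolute constant. Choose $p_n\in C_0^\infty(B_1)$ with $\|p_n\|_2<\epsilon$ and $p_n\to p$ in $L^2(B_1)$. For a solution $\Psi$ on $O$, the function $(1-\Kp_p)\Psi\in L^{48}(B_1)$ is annihilated by $\dbar$. Put
\[
\Psi_n:=(1-\Kp_{p_n})^{-1}(1-\Kp_p)\Psi .
\]
This is a solution in $B_1$ with potential $p_n$, and it is smooth by elliptic regularity. Since $\Kp_{p_n}\to\Kp_p$ in operator norm,
\begin{equation}\label{eq:conv}
\Psi_n\to\Psi\quad\text{in }L^{48}(B_1),\qquad\nabla\Psi_n\to\nabla\Psi\quad\text{in }L^{48/25}_\loc(B_1),
\end{equation}
and we may assume that both limits also hold almost everywhere.

Let $w_n:=\pi^{-1}\log|\cdot|*|p_n|^2$, so that $\Delta w_n=2|p_n|^2$. These functions converge in $L^1(B_1)$, and almost everywhere, to a function $w$ with $\Delta w=2|p|^2$ in $B_1$. The function $\log|\Psi_n|+w_n$ is upper semicontinuous. By \eqref{eq:logX}, it is subharmonic on the open set where it is finite. Hence it is subharmonic in $B_1$, or identically $-\infty$.

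The positive parts of these functions are bounded in $L^1(B_1)$, so the functions are locally uniformly bounded above. By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}, a subsequence either tends to $-\infty$ locally uniformly or converges in $L^1_\loc$ to a subharmonic function. In the first case $\Psi=0$ almost everywhere in $B_1$. In the second case $\log|\Psi|+w$ agrees almost everywhere with a subharmonic function. This completes the proof of (i).

\subsection{Proof of Lemma \ref{lem:rough}(ii)}

Set $Y:=(1-\Kp_p)^{-1}1$ and $Y_n:=(1-\Kp_{p_n})^{-1}1$. They satisfy \eqref{eq:conv}, and $\|Y_n-1\|_{48}\le C\epsilon$. The formula $Y_n=1+T(Y_n\jj p_n)$ extends $Y_n$ to a smooth solution on $\C$ which tends to $1$ at infinity.

We first bound $Y_n$ from below, by the classical similarity principle. Identify $\HH$ with $\C^2$ by $F_1+\jj F_2\mapsto(F_1,F_2)$. Choose a measurable $2\times2$ complex matrix function $M_n$ with
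\[
M_nY_n=Y_n\jj p_n,\qquad\|M_n(z)\|\le|p_n(z)| .
\]
The equation $N_n=I-T(N_nM_n)$ has a solution with $\|N_n-I\|_{L^{48}(B_1)}\le C\epsilon$, given by a Neumann series. Since $M_n$ is bounded and compactly supported, $N_n$ extends to a continuous function in $W^{1,48}_\loc(\C)$ which tends to $I$ at infinity. We have $\dbar(N_nY_n)=0$ on $\C$, so $N_nY_n=(1,0)$ by Liouville's theorem. Thus $Y_n$ is nowhere zero, and
\[
|Y_n|^{-1}\le\|N_n\|,\qquad\bigl|\log|Y_n|\bigr|\le|Y_n-1|+\|N_n-I\| .
\]
Consequently,
\begin{equation}\label{eq:Ybounds}
\|Y_n^{-1}\|_{L^{48}(B_1)}\le C,\qquad\bigl\|\log|Y_n|\bigr\|_{L^{48}(B_1)}\le C\epsilon .
\end{equation}
By Fatou's lemma, $Y^{-1}\in L^{48}(B_1)$.

Let $\widehat p_n$ be the potential obtained from $Y_n$ by \eqref{eq:darboux}. Test \eqref{eq:logX} against a fixed non-negative function in $C_0^\infty(B_1)$ which equals $1$ on $B_{3/4}$. By \eqref{eq:Ybounds}, this gives
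\[
\|\widehat p_n\|^2_{L^2(B_{3/4})}\le C\epsilon .
\]
Now let $\Psi$ be a solution on $O$, and put $f_n:=\Psi_nY_n^{-1}$. By Lemma \ref{lem:smooth},
\[
\Dx_{Y_n}\Psi_n=\partial\Psi_n-\Psi_nY_n^{-1}\partial Y_n
\]
is a smooth solution with the small potential $\widehat p_n$. It is bounded in $L^{16/9}(B_{3/4})$, by \eqref{eq:conv}, \eqref{eq:Ybounds} and the identity $\frac{25}{48}+\frac2{48}=\frac9{16}$. As $16_*=16/9$, estimate \eqref{eq:interior} on $B_{3/4}$ shows that it is bounded in $L^{16}(B_{1/2})$. By \eqref{eq:df} and \eqref{eq:Ybounds}, the functions $f_n$ are then bounded in $W^{1,12}(B_{1/2})$. They converge almost everywhere to $f:=\Psi Y^{-1}$. By Morrey's embedding,
\begin{equation}\label{eq:fconv}
f\in C^{0,5/6}(B_{1/2}),\qquad f_n\to f\quad\text{uniformly, and weakly in }W^{1,12}(B_{1/2}).
\end{equation}
We take $U:=B_{1/2}$.

Let $z_1\in U$. If $f(z_1)=0$, then $|\Psi|/|z-z_1|\le C|z-z_1|^{-1/6}|Y|$, which belongs to $L^4(U)$. If $f(z_1)\ne0$, then $|z-z_1|^{-1}\le C|Y|^{-1}|\Psi|/|z-z_1|$ near $z_1$. Since $|z-z_1|^{-1}$ is not square integrable and $Y^{-1}\in L^{48}$, the function $|\Psi|/|z-z_1|$ cannot belong to $L^4$ near $z_1$. So $\Psi$ vanishes at $z_1$ if and only if $f(z_1)=0$.

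In that case, by \eqref{eq:gauge}, $\Psi\,(z-z_1)^{-1}$ satisfies the stated equation away from $z_1$. It is square integrable near $z_1$. Cutting off a disc of radius $\tau$ about $z_1$ therefore produces an error which tends to zero with $\tau$, and the equation holds across $z_1$. This proves (ii).

\subsection{Proof of Lemma \ref{lem:rough}(iii)}

Let $X_n$ be the approximations of $X$ from \S\ref{sec:approx}, and write $X=qY$ and $X_n=q_nY_n$. By (ii), $q$ has no zeros. By \eqref{eq:fconv}, $|q_n|$ is bounded above, and bounded away from zero, on $B_{1/4}$ for large $n$. We work in $B_{1/4}$.

By \eqref{eq:Ybounds}, the functions $\log|X_n|$ are bounded in $L^{48}$. They converge almost everywhere, hence in $L^1$, to $\log|X|$. Let $p_n'$ be the potential obtained from $X_n$ by \eqref{eq:darboux}. By \eqref{eq:conv}, $p_n'\to p_X$ almost everywhere. For a non-negative $\eta\in C_0^\infty(B_{1/4})$, identity \eqref{eq:logX} gives
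\[
2\int\eta\,|p_n'|^2=2\int\eta\,|p_n|^2+\int\Delta\eta\,\log|X_n|
\longrightarrow 2\int\eta\,|p|^2+\int\Delta\eta\,\log|X| .
\]
Fatou's lemma now shows that $p_X\in L^2_\loc$ and that \eqref{eq:logXineq} holds. Moreover, the $p_n'$ are bounded in $L^2_\loc$, so they converge to $p_X$ weakly in $L^2_\loc$.

Finally, let $\Psi=fY$ be a solution, and put $\Phi_n:=\Dx_{X_n}\Psi_n$. By \eqref{eq:df},
\begin{equation}\label{eq:Phin}
\left(f_nq_n^{-1}\right)_xX_n=\Phi_n,\qquad\left(f_nq_n^{-1}\right)_yX_n=\Phi_n\ii .
\end{equation}
The functions $f_nq_n^{-1}$ are bounded in $W^{1,12}$, and the $X_n$ are bounded in $L^{48}$. So the $\Phi_n$ are bounded in $L^{48/5}$. They converge almost everywhere to $\Phi:=\Dx_X\Psi$, and hence they converge in $L^4$. We can therefore pass to the limit in $\dbar\Phi_n=\Phi_n\jj p_n'$, which shows that $\Phi$ is a solution with potential $p_X$.

We can also pass to the limit in \eqref{eq:Phin}, using weak convergence of the derivatives and strong convergence of $X_n$. This gives $(\Psi X^{-1})_xX=\Phi$ and $(\Psi X^{-1})_yX=\Phi\ii$. So $\Phi=0$ only if $\Psi X^{-1}$ is locally constant.\qed

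\end{document}
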